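\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm,microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cl}{\overline}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ee}{\bm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}
\DeclareMathOperator{\tr}{tr}
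\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diag}{diag}
\title[Uniqueness of complete Calabi--Yau metrics]{Uniqueness and inductive structure of complete Calabi--Yau metrics on divisor complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the complement of a simple normal crossing anticanonical
divisor in a Fano manifold. The components are proportional, and their
number is any integer below the dimension. We prove that there is only
one complete Calabi--Yau metric with the prescribed volume form whose
potential grows at the rate of the generalized Calabi ansatz. Along each
intermediate stratum of the divisor, the rescaled metric converges
smoothly to the product of a flat space and the corresponding metric of
that stratum. This is the inductive structure predicted by Collins and
Li and by Collins, Tong and Yau. No curvature bound or asymptotic
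expansion is assumed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
On a compact Calabi--Yau manifold each K\"ahler class contains exactly
one Ricci flat metric, by the theorems of Calabi and Yau \cite{Yau}.
On the complement of an anticanonical divisor, complete Ricci flat
metrics were constructed by Tian and Yau \cite{TY} for one component,
by Collins and Li \cite{CL} for two, and recently by Li and Liu
\cite{LL} for any number of ample components below the dimension.
In \cite{CL} and \cite[Sections~1 and~2]{CTY} these metrics are
predicted to form an inductive system: near a stratum of the divisor,
the metric should be modeled on the complete metric of that stratum.
For proportional components we prove that the metrics are unique and
that the prediction holds.

Let $X$ be a Fano manifold of dimension $n$ and let
$D=D_1+\dots+D_N\in|-K_X|$ have simple normal crossings. We assume
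$1\le N<n$ and $D_i=\{s_i=0\}\in|d_iL|$ for an ample line bundle $L$.
Fix a positively curved metric on $L$ with $|s_i|\le1$, and set
\[
 \begin{gathered}
 M=X\setminus D,\qquad x_i=-\frac{1}{d_i}\log|s_i|^2,\qquad
 \rho=1+\sum_ix_i,\\
 k=n-N,\qquad \alpha_l=1+\frac{l}{l+k}.
 \end{gathered}
\]
Let $\mu$ be the volume form of a holomorphic $n$-form with simple poles
along $D$. We normalize it by \eqref{eq:ansatz} below; another constant
only rescales the metric. We call $\phi\in C^\infty(M)$
\emph{admissible} if $\omega=dd^c\phi$ is a complete K\"ahler metric and
\begin{equation}\label{eq:admissible}
 \begin{gathered}
 \omega^n=\mu,\\
 C^{-1}\rho^{\alpha_N}-C\le\phi\le C\rho^{\alpha_N}
 \end{gathered}
\end{equation}
for some $C$. Admissible potentials exist by \cite{TY} for $N=1$, by
\cite{CL} for $N=2$, and by \cite[Theorem~1.1 and Section~1.4]{LL} for
all $2\le N<n$. Our proofs do not depend on how they are constructed.

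For functions of $x$, the equation reduces to leading order to the case
$l=N$ of the following problem on $\cC_l=(0,\infty)^l$:
\begin{equation}\label{eq:real}
 \begin{gathered}
 W=\sum_iu_{x_i}>0,\quad D^2u>0,\quad W^k\det D^2u=1\quad\hbox{in }\cC_l,\\
 W=0\quad\hbox{on }\partial\cC_l .
 \end{gathered}
\end{equation}
Collins, Tong and Yau \cite[Corollary~1.1]{CTY} found a positive solution
$\psi_l$, homogeneous of degree $\alpha_l$. Our first result is the
uniqueness theorem.

\begin{theorem}\label{thm:unique}
Any two admissible potentials differ by a pluriharmonic function
$c_0+\sum_ic_ix_i$ with $\sum_{i\ge1}c_i=0$. Thus they define one and the
same metric $\omega_{X,D}$. Moreover,
\[
 \phi=\psi_N(x_1,\dots,x_N)+o(\rho^{\alpha_N})\qquad(\rho\to\infty).
\]
\end{theorem}

Write $N=l+m$ with $l,m\ge1$. Let $Y=D_{l+1}\cap\dots\cap D_N$ and
$D_Y=(D_1+\dots+D_l)|_Y$. The pair $(Y,D_Y)$ satisfies our hypotheses
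with the same $k$, so it has its own metric $\omega_{Y,D_Y}$.
Let $(\sigma,\zeta_{l+1},\dots,\zeta_N)$ be holomorphic coordinates on
$X$ near a point of $Y\setminus D_Y$, with $D_i=\{\zeta_i=0\}$. For
$\xi\in(0,\infty)^m$ and $w\in\C^m$, both indexed by $i>l$, define
\[
 F_R(\sigma,w)=(\sigma,\zeta),\qquad
 \zeta_i=\exp\Bigl(-\frac{d_i}{2}\bigl(R\xi_i+R^{1-\frac{\alpha_l}{2}}w_i\bigr)\Bigr).
\]
This map unwinds the small circles around $Y$ at logarithmic depth
$R\xi$.

\begin{theorem}\label{thm:strata}
For each $\xi\in(0,\infty)^m$ there are $c>0$ and a constant K\"ahler
form $\omega_0$ on $\C^m$ such that, in every such coordinate system,
\[
 R^{\alpha_l-\alpha_N}F_R^*\omega_{X,D}\longrightarrow
 c\,\omega_{Y,D_Y}+\omega_0\quad\hbox{in }C^\infty_{\loc}
 \quad\hbox{as }R\to\infty .
\]
\end{theorem}

For $m=1$ this describes the metric along each component of $D$. Both
theorems depend on the following property of \eqref{eq:real} and on a
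Liouville theorem for its linearization.

\begin{theorem}\label{thm:real}
Let $k,l\ge1$ be integers. If $u\in C^\infty(\cC_l)\cap C^1(\cl\cC_l)$
solves \eqref{eq:real} and $u\le C(1+|x|)^{\alpha_l}$, then $u-\psi_l$
is affine.
\end{theorem}

We do not treat nonproportional components, potentials of other growth,
or the case $N=n$. We also give no rate of convergence in
Theorem~\ref{thm:strata}.

\subsection{Complete Calabi--Yau metrics and related results}
For $N=2$ the behavior in Theorem~\ref{thm:strata} is built into the
gluing construction of \cite{CL}. For $N\ge3$, Li and Liu \cite{LL} obtain
the metric from Dirichlet problems, with estimates for its potential and
its volume growth. They pass to a linearized equation on the orthant and
compensate for its low modes by a degree argument. We pass to a limit of
the same kind, and we show that all the low modes are affine.

Collins, Tong and Yau \cite{CTY} expanded $\psi_l$ at the facets, using
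the work of Jhaveri and Savin \cite{JS}. They proposed a Liouville theorem
as the way to treat the other faces. Collins and Tong \cite{CT} proved a
monotonicity formula and studied the shape of sections at vertices and
along flat sides. Li, Liu, Ma and Zhang \cite{LLMZ} proved that solutions on
$\cC_l\times\R^m$ split off a quadratic form, leaving the factor on
$\cC_l$ undetermined. Their theorem and estimates are our starting point.
For general pairs of cones, homogeneous transport potentials need not be
unique \cite{CFT}.

For $N=1$, uniqueness under stronger asymptotic assumptions was studied
by Chen \cite{Chen}; see also Wang \cite{Wang}. For Euclidean volume
growth, Sz\'ekelyhidi \cite{Sz} derived uniqueness from the harmonic
functions on the tangent cone, and Chiu \cite{Chiu} proved that
subquadratic harmonic functions are pluriharmonic. We follow the same
general plan, but our manifolds collapse at infinity. For a
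Liouville theorem on a product with a compact factor, see Hein
\cite{Hein}.

\subsection{The proof}
Let $u$ be a homogeneous solution of \eqref{eq:real}. We first show that
its linearization has no Neumann solution of degree in $(1,\alpha_l]$.
Adding $k$ variables turns the equation into $\det D^2\tilde u=1$. There
we find a vector field, quadratic in the linearized solution, with
nonnegative divergence. For degrees in this interval its radial flux has
the opposite sign. The calculation is in the tradition of Calabi
\cite{Calabi}. It is closely related to the tensor estimate in moment
coordinates used for the logarithmic Brunn--Minkowski inequality
\cite{OpenAI,LSX}. The boundary terms vanish by induction on $l$, with
the blow-up method of Simon \cite{Simon}. It follows that every
homogeneous solution attracts nearby solutions under magnification at the
vertex. A connected family of transport problems then gives
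Theorem~\ref{thm:real}.

Next we prove that rescaled K\"ahler potentials converge uniformly, up to
the faces, to solutions of the real equation. Real limits of this type
were studied for compact degenerations by Li \cite{YLi}, and we average
lengths as in Li and Tosatti \cite{LT}. The difference of two admissible
potentials is subharmonic for one metric and superharmonic for the other.
Its normalized limit solves the linearized problem, and this gives
Theorem~\ref{thm:unique}.

For Theorem~\ref{thm:strata} we use a complex version of the two
comparisons in \cite{LLMZ}. The squared norms of holomorphic vector
fields and of holomorphic one-forms are subharmonic. They have reciprocal
upper bounds at one large scale, hence at all smaller scales. This lets
us descend to the scale of $Y\setminus D_Y$, where
Theorem~\ref{thm:unique} identifies the limit.

\subsection{Notation}
We use $dd^c=i\partial\bar\partial$ and $\Delta=\tr_\omega dd^c$.
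The symbol $\asymp$ means that the ratio is bounded above and below by
positive constants.
Points of $\R^N$ are written $x=(r,z)$, with $\ee=\partial_r$. On
$\cC_l\times\R^m$ we take $r=x_1$ and $z=(x_2-x_1,\dots,x_l-x_1,y)$, so
that $W=u_r$. The variable dual to $r$ is $s$, and $\cH=\{s>0\}$.
We denote the space of affine functions of $z$ by $\cA$, and set
\[
 [w]_E=\inf_{\ell\in\cA}\sup_E|w-\ell| .
\]

\section{Preliminaries}
We recall the known estimates for the real equation and find the shape of
its sections along a face.

\subsection{Sections}
Let $\Omega=\{r>\gamma(z)\}\subset\R^N$, where $\gamma$ is the maximum of
finitely many affine functions, and put $t=r-\gamma(z)$. A
\emph{solution} on $\Omega$ is a superlinear function
$u\in C^\infty(\Omega)\cap C^1(\cl\Omega)$ satisfying \eqref{eq:real} on
$\Omega$, with $W=u_r$. On a cone, superlinearity is automatic
\cite[Proposition~2.5]{LLMZ}. Set
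\[
 U(r,z)=u(\max\{r,\gamma(z)\},z),\qquad V(p)=\sup_\Omega\,(p\cdot x-u).
\]
A family of solutions, on domains with at most $N$ facets, is
\emph{bounded} if $U$ and $V$ are uniformly bounded on each ball. For
$x_0\in\partial\Omega$ let $u_{[x_0]}$ be $u$ minus its tangent plane at
$x_0$. This plane belongs to $\cA$. Put
$S_h=S_h(x_0)=\{x\in\cl\Omega:u_{[x_0]}(x)<h\}$. Norms and gradients refer
to the metric $g=D^2u$.

\begin{proposition}[\cite{JS,CT,LLMZ}]\label{prop:known}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item In a bounded family the functions $\gamma$ are locally uniformly
Lipschitz. Every sequence has a subsequence converging to a solution,
smoothly in the interior and in $C^1_{\loc}$ for $U$ and $V$.
\item For $x_0\in\partial\Omega$ and $h>0$ there is a linear map $A$ with
$A\ee=T\ee$, $T>0$ and $T^k(\det A)^2=h^{N+k}$, such that the
\emph{normalization} $h^{-1}u_{[x_0]}(x_0+A\,\cdot)$ lies in a bounded
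family depending only on $N,k$.
\item In a bounded family $|\nabla z|\le C$ on each bounded set. If the
domains are invariant in a $z$ direction $y$ in a fixed neighborhood of a
boundary point, then $u_{yy}\le C$ in a smaller neighborhood.
\item Suppose $\Omega$ is a cone whose translation invariant directions
form a space of dimension $N-i$. After a shear $y\mapsto y+Bx'$ along
that space, with $B\ee=0$, we have $u_{[0]}=c\psi(x')+Q(y)$. Here $c>0$,
$Q$ is a positive definite quadratic form on $\R^{N-i}$, and $\psi$ is a
solution on a cone in $\R^i$.
\item Let $x_0=0$ and $\mathcal D_h=\{x\cdot Du_{[0]}\le h\}$. Then
$\frac12S_h\subset\mathcal D_h\subset\cl S_h$, and
$h^{-N/\alpha_N}|\mathcal D_h|$ is nonincreasing in $h$. If it is
constant, then $u_{[0]}$ is homogeneous of degree $\alpha_N$.
\end{enumerate}
\end{proposition}
Parts (i) and (ii) are Caffarelli's theory \cite{Caffarelli} for doubling
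densities. See \cite[Lemmas~2.3, 3.1, 3.2 and the proof of
Proposition~2.9]{LLMZ} and \cite[Section~2.2]{CT}. Part (iii) is
\cite[Proposition~2.9]{LLMZ}, with a quadratic variable added if there is
no invariant direction. Part (iv) is \cite[Theorem~4.1]{LLMZ}, applied
repeatedly. Part (v) is \cite[Proposition~2.6 and Theorem~3.1]{CT}.

We shall also use potentials transporting $dx$ to $s^kdp$ between bounded
convex sets. Their minimal extensions and conjugates are $C^1$ by
\cite[Theorem~1.1]{JS}. Hence they are strictly convex on the closed
domain, and their gradients are homeomorphisms of the closures. If the two
sets agree with $\Omega$ and $\cH$ near $x_0$ and $Du(x_0)$, then (i),
(ii) and (v) apply to the normalizations at $x_0$ as $h\to0$.

By (i), the unit section of a normalization is bounded and contains a ball
of definite size centered on the positive $r$ axis. Therefore
\begin{equation}\label{eq:ST}
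 |S_h|^2T^k\asymp h^{N+k},\qquad \ell\le CT\quad\hbox{on }S_h,
\end{equation}
whenever $\ell$ is affine, $\ell\ge0$ on $\Omega$, $\ell(x_0)=0$ and
$\ell_r=1$. For $x=x_0+t\ee$ define $\delta(x)^2=u_{[x_0]}(x)$. In the
normalization at $(x_0,\delta^2)$, the point $x$ stays in a compact part
of the domain, and $T\asymp t$. In a bounded family (v) gives
$|S_h|\ge ch^{N/\alpha_N}$ for bounded $x_0$ and $h$. Thus
\eqref{eq:ST} gives
\begin{equation}\label{eq:delta}
 \delta^2\ge c\,t^{\alpha_N}\quad\hbox{on bounded sets}.
\end{equation}
The same two facts control the sections at the vertex, as in
\cite[Section~6]{CT}.

\begin{lemma}\label{lem:vertex}
Let $u$ be as in Theorem~\ref{thm:real}. As $\varrho\to0$ and as
$\varrho\to\infty$, the functions $\varrho^{-\alpha_l}u_{[0]}(\varrho x)$
subconverge to homogeneous solutions. For $\varrho\to0$ this also holds
for a transport potential whose domain and target agree with $\cC_l$ and
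$\cH$ near $0$ and $Du(0)$.
\end{lemma}
\begin{proof}
By (v), and by the growth bound when $h$ is large,
$|S_h|\ge ch^{l/\alpha_l}$. By \eqref{eq:ST}, $T\le Ch^{1/\alpha_l}$ and
$S_h\subset B_{CT}$. Hence $h^{-1/\alpha_l}A$ is bounded and has
determinant bounded below. So the rescalings form a bounded family. The
monotone quantity in (v) has finite limits at $0$ and $\infty$, and it is
constant for each limit solution.
\end{proof}

\subsection{Sections along a face}
The splitting theorem prevents the sections from degenerating along a
face. For related estimates see \cite[Section~7]{CT}.

\begin{lemma}\label{lem:face}
Consider a bounded family whose domains agree with $\cC_l\times\R^m$ in a
fixed neighborhood of $0$, where $m\ge0$. For small $|y_0|$ and $h$, the
functions
\[
 h^{-1}u_{[(0,y_0)]}\bigl(h^{1/\alpha_l}x',\,y_0+h^{1/2}y\bigr)
\]
form a bounded family. Every limit as $h\to0$ has the form
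$c\psi(x')+Q(y)$, where $\psi$ is a solution on $\cC_l$ with
$\psi\asymp|x'|^{\alpha_l}$.
\end{lemma}
\begin{proof}
Translate $y_0$ to zero. By (iii), $u_{[0]}(0,y)\le C|y|^2$ for small $y$.
The conjugate of $u_{[0]}$ has the same bound in the variables dual to
$y$. Hence
\[
 \{0\}\times B_{c\sqrt h}\subset S_h\subset\{|x'|\le CT,\ |y|\le C\sqrt h\}.
\]
Let $\pi$ be the projection to $x'$, and put
$\theta=T^{-l}|\pi S_h|\le C$. By convexity
$|S_h|\asymp\theta T^lh^{m/2}$. With \eqref{eq:ST} we obtain
\begin{equation}\label{eq:theta}
 T\asymp\theta^{-\frac{2}{2l+k}}h^{1/\alpha_l},\qquad
 |S_h|\asymp\theta^{\frac{k}{2l+k}}h^{\kappa_l},\qquad
 \kappa_i=\frac{i}{\alpha_i}+\frac{N-i}{2}=\frac N2+\frac{ik}{2(2i+k)}.
\end{equation}

Suppose $\theta$ is not bounded below. Choose members of the family and
heights $h_\nu\to0$ at which $h^{-\kappa_l}|S_h|$ first equals $1/\nu$ as
$h$ decreases from a fixed small value. A limit of the normalizations at
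these heights satisfies
\begin{equation}\label{eq:fast}
 |S_h|\ge h^{\kappa_l}|S_1|\qquad(h\ge1).
\end{equation}
Its domain is $\{\ell_1>0,\dots,\ell_l>0\}$, where
$\ell_j=\lim T_\nu^{-1}x_j\circ A_\nu$. If the $\ell_j$ were independent,
then $T_\nu^{-1}\pi S_{h_\nu}$ would contain a ball of definite size,
contrary to $\theta\to0$. So they have rank $i<l$. Apply (iv), and then
(v) to the factor in $\R^i$. We obtain $|S_h|\le Ch^{\kappa_i}$ for
$h\ge1$. Since $\kappa_i<\kappa_l$, this contradicts \eqref{eq:fast}.

Thus $\theta\asymp1$. By \eqref{eq:theta}, the map
$\diag(h^{1/\alpha_l},h^{1/2})^{-1}A$ and its inverse are bounded. This
proves the first assertion. Each limit is comparable to
$|x'|^{\alpha_l}+|y|^2$. By (iv) it equals $c\psi(x')+Q(y+Bx')$, and
$B=0$ because $\alpha_l<2$.
\end{proof}

A \emph{model of order $i$} is a solution obtained from $c\psi_i(x')+Q(y)$
by an affine change of variables preserving the direction $\ee$ and the
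addition of an element of $\cA$.

\begin{lemma}\label{lem:models}
In the setting of Lemma~\ref{lem:face}, assume that
Theorem~\ref{thm:real} holds in dimensions at most $l$. Let $x_\nu\to0$ be
boundary points and let $h_\nu\to0$. The normalizations at
$(x_\nu,h_\nu)$ subconverge to a model of order at most $l$.
\end{lemma}
\begin{proof}
Write $x_\nu=(x_\nu',y_\nu)$ and $H_\nu=|x_\nu'|^{\alpha_l}$. If
$H_\nu/h_\nu$ is bounded, apply Lemma~\ref{lem:face} at $(0,y_\nu)$ with
height $h_\nu$. The limit is $c\psi_l+Q$ and the images of $x_\nu$ are
bounded, so the assertion follows. If $H_\nu/h_\nu\to\infty$, apply
Lemma~\ref{lem:face} with height $H_\nu$. We obtain a new bounded family
in which the images of $x_\nu$ subconverge to a point on an open face of
codimension less than $l$. We conclude by induction on $l$.
\end{proof}

We record an elementary fact. Let $E_R$, $R\ge1$, be increasing sets with
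$\sup_{E_{\lambda R}}|\ell|\le C\lambda^a\sup_{E_R}|\ell|$ for all
$\ell\in\cA$ and $\lambda\ge1$. Let $b>a$, and let $\ell_1\in\cA$ attain
$[w]_{E_1}$. Summing the differences of the best approximations at dyadic
scales gives
\begin{equation}\label{eq:telescope}
 [w]_{E_R}\le\eps R^b\ \ (1\le R\le R_0)\quad\Longrightarrow\quad
 \sup_{E_R}|w-\ell_1|\le C\eps R^b\ \ (1\le R\le R_0).
\end{equation}

\subsection{Ricci flat manifolds}
On a complete Ricci flat K\"ahler manifold we use Bishop--Gromov
comparison and the following estimates on concentric balls:
\begin{align}
 \sup_{B_\varrho}w&\le C_n\bigl(\inf_{B_\varrho}w+\varrho^2\bigr)
 &&\hbox{if }w\ge0\hbox{ and }\Delta w=n\hbox{ in }B_{2\varrho},\label{eq:harnack}\\
 \sup_{B_\varrho}|\nabla w|&\le C_n\bigl(\varrho^{-1}\sup_{B_{2\varrho}}|w|+\varrho|\Delta w|\bigr)
 &&\hbox{if }\Delta w\hbox{ is constant},\label{eq:gradient}\\
 \sup_{B_\varrho}w&\le C_n\operatorname{avg}_{B_{2\varrho}}w
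 &&\hbox{if }w\ge0\hbox{ and }\Delta w\ge0.\label{eq:mean}
\end{align}
The first two follow from the estimate of Cheng and Yau \cite{CY} on the
product with a line, after subtracting a quadratic function on the line.
The third is due to Li and Schoen \cite{LS}. By the Bochner formula, the
squared norm of a holomorphic vector field or one-form is subharmonic.

\section{The linearized equation and the Liouville theorems}
We study the linearization of \eqref{eq:real} up to the boundary and prove
Theorem~\ref{thm:real}. For a solution $u$ put
\[
 \cL f=u^{ij}f_{ij}+\frac{k}{W}f_r=\partial_i(u^{ij}f_j).
\]
A \emph{test function} is a function $\chi\in C_c^\infty(\R^N)$ with
$\chi_r=0$ near $\partial\Omega$. By Proposition~\ref{prop:known}(iii),
$|\nabla\chi|$ and $\cL\chi$ are bounded. A \emph{Neumann solution} is a
function $f\in C^\infty(\Omega)$, bounded on bounded sets, with
$\int_\Omega f\cL\chi\,dx=0$ for all test functions. Elements of $\cA$ are
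Neumann solutions. The condition passes to limits when the solutions $u$
converge in a bounded family and the functions $f$ are uniformly bounded
on bounded sets.

\subsection{Regularity at a facet}
The partial Legendre transform $K(s,z)=\min_r(u(r,z)-sr)$ is convex in
$z$, and
\begin{equation}\label{eq:legendre}
 K_{ss}+s^k\det D_z^2K=0,\qquad K_s(0,z)=-\gamma(z).
\end{equation}
Let $\cK=\operatorname{cof}D_z^2K$. In the coordinates $(s,z)=(W,z)$,
\begin{equation}\label{eq:linear}
 \cL f\,dx=(f_{ss}+s^k\cK^{ab}f_{ab})\,ds\,dz,\qquad\partial_a\cK^{ab}=0,
\end{equation}
and test functions are independent of $s$ near $s=0$.

\begin{lemma}\label{lem:facet}
Let $f$ be a Neumann solution. Near a point where $\Omega$ agrees with
$\{r>0\}$, the functions $K$ and $f$ are smooth in $(s,z)$ up to $s=0$.
Moreover,
\begin{equation}\label{eq:expansion}
 u=u_0(z)+r^{\alpha_1}u_1(z)+r^{2\alpha_1}u_2,\qquad
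 f=f_0(z)+r^{\alpha_1}f_1(z)+r^{2\alpha_1}f_2,
\end{equation}
where $D^2u_0>0$, $u_1>0$, and $u_2,f_2$ are smooth functions of
$(r^{1/(k+1)},z)$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:known}(iii), $cI\le D^2_zK\le CI$. With
$\tau=\frac{2}{k+2}s^{(k+2)/2}$, the operator in \eqref{eq:linear} is a
positive multiple of
\[
 \diver\bigl(\tau^{\frac{k}{k+2}}\diag(1,\cK)\,D\,\cdot\,\bigr).
\]
We use two results on finite energy solutions with the natural boundary
condition. Solutions of the homogeneous equation satisfy a H\"older
estimate \cite{FKS}. If $\cK$ is H\"older continuous, then solutions have
H\"older continuous gradient \cite{STV}. The latter result allows a right
side $\tau^{k/(k+2)}(G+\partial_{z_a}G^a)$, with $G^a$ H\"older continuous
and $G\in L^p$ for large $p$.

\step{H\"older continuity of $\cK$}
Difference quotients in \eqref{eq:legendre} show that $w=K_{z_a}$ is a
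finite energy solution. Fix a small $\eps>0$. We claim that
$[w]_{B^+_\varrho}\le C\varrho^{2-\eps}$ on half balls in $(\tau,z)$
centered on $\tau=0$. Otherwise choose centers and radii
$\varrho_\nu\to0$ for which $\varrho^{\eps-2}[w]_{B_\varrho^+}$ tends to
infinity and is at least half its value at each larger radius, up to a
fixed one. Rescale to radius one, subtract the best approximation and
divide by the error. By \eqref{eq:telescope} and the H\"older estimate, a
subsequence converges locally uniformly to a function $w_\infty$ with
\[
 [w_\infty]_{B_1^+}=1,\qquad \sup_{B_R^+}|w_\infty|\le CR^{2-\eps}\quad(R\ge1).
\]
By Lemma~\ref{lem:face} with $l=1$, the rescaled matrices $\cK$
subconverge in $\{\tau>0\}$ to a constant. Apply the Caccioppoli
inequality repeatedly to the $z$ derivatives of $w_\infty$. It follows
that $w_\infty$ is a polynomial in $z$, and it is affine in $z$ by the
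growth bound. The equation and the boundary condition make its
coefficients independent of $\tau$. This contradiction proves the claim.
Interior estimates at scale $\tau$ now give $|D^2w|\le C\tau^{-\eps}$.
Thus $|D\cK|\le C\tau^{-\eps}$.

\step{Higher derivatives}
Let $w$ be a $z$ derivative of $K$ of order $j\ge2$. When all derivatives
are placed on a test function, it satisfies
\[
 w_{ss}+s^k\partial_a(\cK^{ab}w_b)=s^kG_j .
\]
Here $G_2=O(\tau^{-2\eps})$. For $j\ge3$, $G_j$ is a sum of mixed
discriminants of Hessians. Writing each as a divergence in its factor of
highest order gives $G_j=\partial_aG_j^a$, with $G^a_j$ polynomial in the
$z$ derivatives of $K$ of order at most $j$. Suppose these derivatives are
H\"older continuous, and mollify the equation in $z$. The mollified
function has zero $s$ derivative at $s=0$. The commutator with $\cK$ is
the divergence of a field bounded by $C\tau^{-\eps}\sup|w|$. The
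Caccioppoli inequality therefore shows that $w$ is a finite energy
solution, and so $Dw$ is H\"older continuous. By induction this holds for
all $j$. The same argument then applies to $f$ and to its $z$ derivatives
in turn.

Integrating \eqref{eq:legendre} and \eqref{eq:linear} twice in $s$, and
repeating, proves smoothness. It also gives
$K=K_0(z)+s^{k+2}K_1(z)+O(s^{2k+4})$ with $K_1<0$, and an expansion of the
same form for $f$. Since $r=-K_s$ and $u=K+sr$, we obtain
\eqref{eq:expansion}.
\end{proof}

\subsection{Cutoff functions and comparison}
The faces of codimension at least two can be removed from the energy
estimates.

\begin{lemma}\label{lem:cutoff}
Let $u$ be a solution on $\cC_l\times\R^m$ and let $E$ be a bounded subset.
There are $p>1$, depending only on $N,k$, and smooth functions
$0\le\eta_\nu\le1$ with the following properties. They vanish near the
points of $\cl E$ on faces of codimension at least two, they tend to one
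in the interior, and
\[
 \int_E\delta^{-p}<\infty,\qquad
 \int_E\bigl(|\nabla\eta_\nu|^2+|\nabla\eta_\nu|\delta^{-p}\bigr)\to0 .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:delta}, $\delta^{-p}$ is locally integrable for
$p<2/\alpha_N$, uniformly in a bounded family. Consider a small compact
part of an open face of codimension $j\ge2$, in local coordinates
$(x',y)$. Take $\eta=1-\chi_0(\varrho^{-2/\alpha_j}x')\chi_1(y)$. Here
$\chi_0$ is a test function on $\cC_j$ equal to one near $0$, and $\chi_1$
is a fixed cutoff. Cover the support of $1-\eta$ by sections of height
comparable to $\varrho^2$ and use Lemma~\ref{lem:face}. We obtain
$|\nabla\eta|\le C\varrho^{-1}$, and the integral for $\eta$ is at most
$C\varrho^{2j/\alpha_j-1-p}$. Since $2j/\alpha_j>2$, this tends to zero
for $p$ near one. Countably many such compact parts cover the faces.
Choose their cutoffs with a small sum of norms, pass to a finite subcover
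of the part in $\cl E$, and multiply.
\end{proof}

By Lemmas~\ref{lem:facet} and~\ref{lem:cutoff}, Neumann solutions satisfy
\begin{equation}\label{eq:cacc}
 \int\chi^2|\nabla f|^2\le4\int f^2|\nabla\chi|^2
\end{equation}
for test functions $\chi$, and integration by parts produces no boundary
term. The next lemma uses the comparison function from
\cite[Lemma~3.3]{LLMZ}, which is based on work of Jian and Tu.

\begin{lemma}\label{lem:layer}
Let $N\ge2$ and let $u$ belong to a bounded family of affine rescalings of
solutions on $\cC_N$. Let $w$ be a Neumann solution, or let
$w\in C^2(\Omega)\cap C^1(\cl\Omega)$ satisfy $\cL w\ge0$ and $w_r=0$ on
$\partial\Omega$. For $R,\eps>0$ there is $t_0>0$, independent of $u,w$,
such that
\[
 \sup_{B_R\cap\Omega}w\le\sup_{B_{R+1}\cap\{t\ge t_0\}}w^++
 \eps\sup_{B_{R+1}\cap\Omega}w^+ .
\]
\end{lemma}
\begin{proof}
Let $x=x_0+t\ee\in B_R$ with $t<t_0$. Let $\ell$ be as in \eqref{eq:ST}
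and put
\[
 F=u_{[x_0]}-\frac{N+k}{k+2}\,\ell W .
\]
Since $\cL u_{[x_0]}=N+k$ and $\cL(\ell W)=k+2$, we have $\cL F=0$. Also
$F_r\le0$. On $G=B_{1/2}(x_0)\cap\{0<t<t_0\}$ we have
$|F-u_{[x_0]}|<\eps'$, where $\eps'\to0$ as $t_0\to0$. We may assume
$F(x)\le\eps'$. By uniform strict convexity, $u_{[x_0]}\ge c_0>0$ on
$\partial B_{1/2}(x_0)$. Denote the two suprema on the right of the
assertion by $a$ and $b$; we may assume $b>0$. Then
$v=w-a-bc_0^{-1}(F+\eps')$ is negative near the top and the side of $G$.

We show that $v\le0$ in $G$. In the second case, $v+\eps''r$ with
$\eps''>0$ is a strict subsolution and increases along $\ee$ at
$\partial\Omega$. So it has no maximum in $G$ or on its bottom. In the
first case $v_s\ge0$ on the open facets by Lemma~\ref{lem:facet}. Hence
\[
 \int_G\eta_\nu^2|\nabla v^+|^2\le4\int_G(v^+)^2|\nabla\eta_\nu|^2\to0,
\]
and $v^+=0$. Thus $w(x)\le a+2\eps'b/c_0$.
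\end{proof}

In the second case the proof uses only the equation in $B_{R+1}$, the
modulus of continuity of $Du$ and the strict convexity there.

\subsection{A divergence identity}
For a function $f$ on $\Omega$ and $v\in\R^k$ put
$\tilde f(x,v)=f(x+\frac12|v|^2\ee)$. At $v=0$,
\[
 D^2\tilde u=\diag(D^2u,\,WI_k),\qquad D^2\tilde f=\diag(D^2f,\,f_rI_k).
\]
These functions are invariant under $v\mapsto-v$ and under the unimodular
affine maps $(x,v)\mapsto(x-(v\cdot b+\frac12|b|^2)\ee,\,v+b)$. Hence
$\det D^2\tilde u=1$ everywhere, and $\cL f=0$ gives
$\tilde u^{ab}\tilde f_{ab}=0$.

We define the following tensors in linear coordinates in which
$\tilde u_{ab}=\delta_{ab}$ at the given point:
\[
 \begin{gathered}
 P_{ab}=\tilde f_{ab},\qquad P'_{ab}=\tilde f_{ab}-\tilde u_{abc}\tilde f_c,\qquad
 \cY=P\nabla\tilde f,\qquad\cY'=P'\nabla\tilde f,\\
 \cX_c=P_{ab}\tilde f_{abc}-P_{cb}\tilde f_{aab}
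 -\frac12\tilde u_{abc}P_{ad}P_{db},\\
 J_{abc}=\tilde f_{abc}-\frac13\bigl(\tilde u_{abd}P_{dc}+\tilde u_{bcd}P_{da}+\tilde u_{cad}P_{db}\bigr).
 \end{gathered}
\]

\begin{lemma}\label{lem:identity}
Take divergences with respect to Lebesgue measure. At a point where
$P=\diag(\lambda_a)$,
\begin{equation}\label{eq:identity}
 \begin{gathered}
 \diver\cY=|P|^2,\qquad\diver\cY'=|P'|^2,\\
 \diver\cX=|J|^2+\frac1{12}\sum_{a,b,c}\tilde u_{abc}^2(\lambda_a-\lambda_b)^2 .
 \end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
Omit the tildes. Differentiating the two equations gives
\[
 u_{aac}=0,\qquad u_{aacd}=u_{abc}u_{abd},\qquad f_{aac}=u_{abc}f_{ab}.
\]
So $u^{ab}$ and $S^{ab}=u^{ac}f_{cd}u^{db}$ are divergence free. Since
$\cY^a=S^{ab}f_b$, the first identity follows. The field $Z=\nabla f$ is
divergence free, and $\partial_bZ^a=P'_{ab}$. Since
$\cY'=Z^b\partial_bZ$, the second identity follows.

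Write $\cX=\cX^1-\cX^2-\frac12\cX^3$ for the three terms of $\cX$, and put
$I=\sum f_{abc}u_{abc}\lambda_a$. Using
$\partial_cS^{ab}=f_{abc}-u_{abc}(\lambda_a+\lambda_b)$, we find
\[
 \begin{aligned}
 \diver\cX^1&=\sum f_{abc}^2-2I+f_{ab}f_{abcc},\\
 \diver\cX^2&=f_{ab}f_{abcc}-I,\\
 \diver\cX^3&=\sum u_{abc}^2\lambda_a^2+2I-\sum u_{abc}^2(2\lambda_a^2+\lambda_a\lambda_b).
 \end{aligned}
\]
Therefore
\[
 \diver\cX=\sum f_{abc}^2-2I+\frac12\sum u_{abc}^2(\lambda_a^2+\lambda_a\lambda_b).
\]
On the other hand,
$|J|^2=\sum f_{abc}^2-2I+\frac13\sum u_{abc}^2(\lambda_a^2+2\lambda_a\lambda_b)$.
The difference is $\frac16\sum u_{abc}^2(\lambda_a^2-\lambda_a\lambda_b)$,
which is the last term of \eqref{eq:identity}.
\end{proof}

In the volume preserving coordinates $(x+\frac12|v|^2\ee,v)$, the three
vector fields are independent of $v$ and have no $v$ component. We regard
them as vector fields on $\Omega$, where \eqref{eq:identity} still holds.

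\subsection{The Liouville theorems}
We prove the next proposition and Theorem~\ref{thm:real} together, by
induction on $l$.

\begin{proposition}\label{prop:liouville}
Let $u$ be a homogeneous solution on $\cC_l$. Every Neumann solution with
$|f|\le C(1+|x|)^{\alpha_l}$ belongs to $\cA$.
\end{proposition}

For $l=1$ both statements follow by integrating \eqref{eq:legendre} and
\eqref{eq:linear}. For the rest of this section let $l\ge2$, and assume
both statements in lower dimensions. Write $\alpha=\alpha_l$ and
$\beta=\alpha-1$. We first estimate the vector fields near the boundary.

\begin{lemma}\label{lem:fields}
Let $u$ be a homogeneous solution on $\cC_l$ and let $f$ be a Neumann
solution. The norms of $\cX,\cY,\cY'$ are bounded near each point of an
open facet. For every $p>1$ they are $O(\delta^{-p})$ on compact subsets
of $\cl\cC_l\setminus\{0\}$.
\end{lemma}
\begin{proof}
\step{Facets}
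Near a point $(r_0,z_0)$ put $\varrho=r_0^{\alpha_1/2}$ and substitute
$(r,v,z)=(r_0r',r_0^{1/2}v',z_0+\varrho z')$. Subtract affine functions of
$z$ and divide by $\varrho^2$. By \eqref{eq:expansion}, the functions
$\tilde u,\tilde f$ become
\[
 Q(z')+c\vartheta,\qquad Q'(z')+c'\vartheta,\qquad
 \vartheta=\Bigl(r'+\frac12|v'|^2\Bigr)^{\alpha_1},
\]
up to errors $O(\varrho)$ in $C^3$ near $(1,0,0)$. Here $Q,Q'$ are
quadratic forms. For this pair, $P$ is scalar on the $(r',v')$ block. The
third derivatives are supported on that block and are trace free, because
$\det D^2\vartheta$ is constant. So all three terms of $\cX$ vanish.
Scaling back multiplies norms of $\cX$ by $\varrho^{-1}$, and we obtain
$|\cX|\le C$. Also $|P|+|\nabla f|\le C$, and the $(r',v')$ component of
$\nabla\tilde f$ has norm $O(\varrho)$. This gives $|P'|\le C$. We note for
later use that $|\nabla r|\asymp r^{1-\alpha_1/2}\to0$ at the facet.

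\step{Neumann solutions on a model}
Fix $0<\eps<2-2/\alpha_1$. Consider $c\psi_i+Q$ with $i<l$, and a Neumann
solution $w$ with $[w]_{S_{R^2}}\le CR^{2-\eps}$ for $R\ge1$. By
\eqref{eq:telescope}, $|w|\le CR^{2-\eps}$ on $S_{R^2}$. Mollify in $y$
and apply \eqref{eq:cacc} repeatedly to the $y$ derivatives. It follows
that $w$ is a polynomial in $y$, so $w=w_0(x')+y\cdot w_1(x')$. The
functions $w_0,w_1$ are Neumann solutions on $\cC_i$, and they belong to
$\cA$ by the induction hypothesis. Since $1+2/\alpha_i>2$, $w_1$ is
constant. Thus $w\in\cA$.

\step{The other faces}
We claim that, for $x_0$ in a compact subset of
$\partial\cC_l\setminus\{0\}$,
\begin{equation}\label{eq:campanato}
 [f]_{S_{\varrho^2}(x_0)}\le C\varrho^{2-\eps}\qquad(0<\varrho\le1).
\end{equation}
Otherwise choose $x_\nu$ and $\varrho_\nu\to0$ as in the proof of
Lemma~\ref{lem:facet}. Normalize $u$ at $(x_\nu,\varrho_\nu^2)$, subtract
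the best approximation from $f$, and divide by the error. We obtain
Neumann solutions $w_\nu$, uniformly bounded on bounded sets, with
$[w_\nu]_{S_1}=1$ and $[w_\nu]_{S_{R^2}}\le2R^{2-\eps}$ for
$1\le R\le1/\varrho_\nu$. By Lemma~\ref{lem:models}, the normalizations
subconverge to a model of order less than $l$. By the preceding step,
$w_\nu$ subconverges in the interior to an element of $\cA$. After
subtracting it, Lemma~\ref{lem:layer} shows that the convergence is uniform
on $S_1$. This contradiction proves \eqref{eq:campanato}.

The best approximations at the radii $\varrho$ and $2\varrho$ differ by
$O(\varrho^{2-\eps})$ on $S_{\varrho^2}$. By
Proposition~\ref{prop:known}(iii), their gradients differ by
$O(\varrho^{1-\eps})$ there. Sum over dyadic radii, and apply interior
estimates in the normalization at $(x_0,\delta^2)$. We obtain
\[
 |\nabla f|\le C,\qquad|P|\le C\delta^{-\eps},\qquad
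 |D^3\tilde f|\le C\delta^{-1-\eps},\qquad|D^3\tilde u|\le C\delta^{-1}.
\]
These bounds prove the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:liouville}]
Let $\cE=x\cdot\partial_x=\beta\nabla u$.

\step{Reduction to a homogeneous function}
Use the inner product of $L^2(e^{-\beta u}dx)$. For Neumann solutions
$f,f'$ of polynomial growth, integration by parts gives
\begin{equation}\label{eq:symmetric}
 (\cE f,f')=\int g(\nabla f,\nabla f')e^{-\beta u}dx=(f,\cE f').
\end{equation}
Suppose the proposition fails. We may take $f\ne0$ orthogonal to $\cA$.
Put $f^a(x)=f(e^ax)$ and $H(a)=\|f^a\|^2$. By \eqref{eq:symmetric}, $H$ is
nondecreasing, $f^a\perp\cA$, and $(f^a,f^b)=H(\frac{a+b}2)$. Hence
$\log H$ is convex. Its slope increases to a limit $2d$ with
$0\le d\le\alpha$.

Let $M(R)=\sup_{B_R}|f|$. By Lemma~\ref{lem:layer}, scaling and interior
estimates,
\[
 M(R)\le2^{-\alpha-1}M(2R)+CH(\log R)^{1/2}.
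\]
Iteration gives $M(R)\le CH(\log R)^{1/2}$. Thus
$|f^a|\le C\|f^a\|(1+|x|)^\alpha$. As $a\to\infty$, the functions
$f^a/\|f^a\|$ subconverge in the interior and in $L^2$. For each $b$,
\[
 \frac{\|f^{a+b}-e^{db}f^a\|^2}{H(a)}
 =\frac{H(a+b)-2e^{db}H(a+\frac b2)}{H(a)}+e^{2db}\to0 .
\]
We may therefore assume that $f$ is homogeneous of degree $d$, with
$f\ne0$ and $f\perp\cA$. The Brascamp--Lieb inequality \cite{BL} on the
convex set $\cC_l$ states that
$\beta\|f\|^2\le\int|\nabla f|^2e^{-\beta u}$. By \eqref{eq:symmetric},
$d\ge\beta$.

If $l=2$, then $\cK=1$. The second part of the proof of
Lemma~\ref{lem:facet} then applies to $f$ also at the vertex. So $f$ is
smooth in $(s,z)$, and $f=f_0(z)+O(s^{k+2})$. The function $s^{k+2}$ has
degree $2>d$ in $x$. Taylor expansion at the vertex gives $f\in\cA$, a
contradiction. From now on $l\ge3$.

\step{Integration of the identities}
Write $\langle\,\cdot\,\rangle$ for the integral over $\{u=1\}$ with
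respect to the cone measure. On this set $|\cE|^2=\alpha\beta$. Let
$\mathcal Z$ be one of $\cX,\cY,\cY'$. Multiply $\diver\mathcal Z\ge0$ by
$\eta_\nu\chi(u)$, where $0\le\chi\in C_c^\infty(0,\infty)$, and integrate.
There is no contribution from a facet, since $|\mathcal Z|$ is bounded and
$|\nabla r|\to0$. The term containing $\nabla\eta_\nu$ tends to zero by
Lemmas~\ref{lem:cutoff} and~\ref{lem:fields}. Fatou's lemma shows that
$\chi(u)\diver\mathcal Z$ is integrable, and we can pass to the limit. If
$\diver\mathcal Z$ has degree $j$, we obtain
\begin{equation}\label{eq:flux}
 \alpha\beta\langle\diver\mathcal Z\rangle=(l+j)\langle g(\mathcal Z,\cE)\rangle .
\end{equation}
Here $j=2d-2\alpha$ for $\cY,\cY'$, and $j=2d-3\alpha$ for $\cX$.

At $v=0$ write $P=\diag(P_0,P_1)$ for the $x$ and $v$ blocks in an
orthonormal frame. The $v$ block of $P'$ vanishes, because
$g(\nabla f,\nabla W)=f_r$. Homogeneity gives
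\begin{equation}\label{eq:euler}
 \begin{gathered}
 D^3\tilde u(\cE)=\diag\bigl((\alpha-2)I,\ \beta I\bigr),\qquad
 D^3\tilde f(\cE)=\diag\bigl((d-2)P_0,\ (d-1)P_1\bigr),\\
 P\cE=(d-1)\nabla f,\qquad P'\cE=(d-\beta)\nabla f .
 \end{gathered}
\end{equation}
Since $l+2d-2\alpha\ge l-2>0$, \eqref{eq:flux} for $\cY,\cY'$ gives
\[
 \langle|P|^2\rangle=c_0(d-1),\qquad\langle|P'|^2\rangle=c_0(d-\beta)
\]
with one constant $c_0>0$. If $d=1$, then $P=0$ and $f\in\cA$. So
$1<d\le\alpha$. Normalize $\langle|P|^2\rangle=1$ and set $P_*=(d-1)P'$.
Then
\[
 \langle|P_*|^2\rangle=(d-1)(d-\beta)=\beta+d(d-\alpha).
\]
By \eqref{eq:euler} and $\tilde f_{aac}=\tilde u_{abc}P_{ab}$,
\begin{align*}
 g(\cX,\cE)&=(d-2)|P_0|^2+(d-1)|P_1|^2-(d-1)\,P\cdot(P-P')
 -\frac{\alpha-2}2|P_0|^2-\frac\beta2|P_1|^2\\
 &=-\frac12|P_0|^2-\frac\beta2|P|^2+P_0\cdot P_* .
\end{align*}
Consequently
\begin{equation}\label{eq:sign}
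 \langle g(\cX,\cE)\rangle=-\frac12\langle|P_0-P_*|^2\rangle-\frac12d(\alpha-d)\le0 .
\end{equation}

\step{The case $l+2d>3\alpha$}
By \eqref{eq:identity}, \eqref{eq:flux} and \eqref{eq:sign}, we have $J=0$
and $\tilde u_{abc}(\lambda_a-\lambda_b)=0$. Hence
$\partial_c(\tilde u^{ad}\tilde f_{db})=\tilde f_{abc}-\tilde u_{abc}\lambda_b=0$.
So there are a constant matrix $B$ and a constant $\lambda$ with
\[
 D^2f=D^2u\,B,\qquad f_r=\lambda W,\qquad\tr B+k\lambda=0 .
\]
Differentiating the second equation gives $B\ee=\lambda\ee$. The first
gives $Bx=(d-1)\nabla f$. At the facet $x_i=0$ we have
$g(\nabla f,\nabla x_i)\to0$, so $(Bx)_i$ vanishes there. Thus $B$ is
diagonal in the coordinates $x_1,\dots,x_l$, in which $\ee=(1,\dots,1)$.
It follows that $B=\lambda I$ and $\lambda=0$. Then $P=0$, a contradiction.

\step{The remaining case}
If $l+2d\le3\alpha$, then $l=3$, $k=1$, $\alpha=\frac74$ and
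$1<d\le\frac98$. In particular $|l+2d-3\alpha|\le\frac14$ and
$\langle|P_*|^2\rangle\le\frac1{16}$. From \eqref{eq:euler},
\[
 J(\cE)=\frac13\diag\bigl((2d-2\alpha-1)P_0+P_*,\ 2(d-\alpha)P_1\bigr).
\]
Put $q^2=\langle|P_0|^2\rangle$ with $q\ge0$. We have
$\frac94\le|2d-2\alpha-1|\le\frac52$ and $\alpha-d\ge\frac58$. Therefore
\[
 \alpha\beta\langle\diver\cX\rangle\ge\langle|J(\cE)|^2\rangle
 \ge\frac9{16}q^2-\frac5{36}q+\frac{25}{144}(1-q^2).
\]
The right side of \eqref{eq:flux} is at most
$\frac14(\frac12q^2+\frac38+\frac14q)$. These bounds give
$76q^2-58q+23\le0$. This is impossible, since the discriminant is negative.
\end{proof}

We now pass from the linearized equation to the nonlinear one.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
\step{Stability at the vertex}
Fix a homogeneous solution $u_*$. For a function $u$ solving
\eqref{eq:real} in a neighborhood of $0$ in $\cl\cC_l$, put
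$e(\varrho)=\varrho^{-\alpha}[u-u_*]_{B_\varrho\cap\cC_l}$. We claim that
there is $\Lambda>1$, depending only on $u_*$, such that
\begin{equation}\label{eq:stable}
 \sup_{[\varrho,\Lambda\varrho]}e\le\Lambda^{-1}\quad\Longrightarrow\quad
 e(\varrho)\le\frac12\sup_{[\varrho,\Lambda\varrho]}e
\end{equation}
whenever $u$ solves the equation in $B_{\Lambda\varrho}$.

Otherwise, after scaling and subtracting elements of $\cA$, there are
solutions $u_\nu$ in $B_\nu$ and numbers $e_\nu\to0$ such that
$w_\nu=(u_\nu-u_*)/e_\nu$ satisfies $[w_\nu]_{B_1}=1$. By
\eqref{eq:telescope} we may assume $|w_\nu|\le C(1+|x|)^\alpha$. The convex
extensions $U_\nu$ converge to the $C^1$ function $U_*$, so their gradients
converge locally uniformly. In the interior the convergence is smooth, and
$w_\nu$ subconverges smoothly to a function $f$.

To identify the boundary condition, put $f_\nu=(K_\nu-K_*)/e_\nu$. Its
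value lies between the values of $w_\nu$ at the two minimizing points.
Hence $f_\nu$ is locally bounded and tends to $f$ in $\{s>0\}$. By
\eqref{eq:legendre}, for each test function,
\[
 \int f_\nu\bigl(\chi_{ss}+s^k\cK_\nu^{ab}\chi_{ab}\bigr)ds\,dz=0,\qquad
 \cK_\nu=\int_0^1\operatorname{cof}D_z^2\bigl(\theta K_\nu+(1-\theta)K_*\bigr)d\theta .
\]
The cofactors of bounded convex functions are locally bounded in $L^1(dz)$,
here uniformly in $s$. We can therefore pass to the limit, and $f$ is a
Neumann solution. By Proposition~\ref{prop:liouville}, $f\in\cA$.
Concavity of the logarithm of the equation gives
$\cL_{u_*}w_\nu\ge0\ge\cL_{u_\nu}w_\nu$. By Lemma~\ref{lem:layer} and the
remark after it, $w_\nu-f\to0$ uniformly on $B_1$. This contradiction
proves \eqref{eq:stable}.

If $e<\Lambda^{-1}$ on one interval $[\varrho,\Lambda\varrho]$, then by
\eqref{eq:stable} and continuity this bound persists at all smaller radii.
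Applying \eqref{eq:stable} again gives $e\to0$ at the vertex.

\step{Uniqueness of the homogeneous solution}
Let $u^0,u^1$ be homogeneous solutions. For $0\le\theta\le1$ put
\[
 O_\theta=(1-\theta)\{u^0<1\}+\theta\{u^1<1\},\qquad
 O'_\theta=\Bigl\{p\in\cH:\sup_{x\in O_\theta}p\cdot x<c_\theta\Bigr\}.
\]
These are bounded convex sets, and $O_\theta$ agrees with $\cC_l$ near
$0$. Choose $c_\theta$ so that $\int_{O'_\theta}s^kdp=|O_\theta|$. Let
$u^\theta$ be the transport potential with $u^\theta(0)=0$. For
$\theta=0,1$ we have $c_\theta=\alpha$, and we recover the given
solutions. By uniqueness of optimal transport, the minimal extensions of
$u^\theta$ depend continuously on $\theta$. They are convex and $C^1$, so
the same is true of their gradients.

The point $p_0=Du^\theta(0)$ lies on $\partial O'_\theta$. Suppose
$p_0\cdot x=c_\theta$ for some $x\in\cl O_\theta$. Then
$u^\theta(x)\le\sup_{O'_\theta}p\cdot x=p_0\cdot x$, contrary to strict
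convexity. Thus $O'_\theta$ agrees with $\cH$ near $p_0$, and $u^\theta$
solves \eqref{eq:real} near $0$, locally uniformly in $\theta$.

By Lemma~\ref{lem:vertex}, $u^\theta$ has a homogeneous blow-up $u_*$ at
$0$. The inequality $e<\Lambda^{-1}$ then holds on some interval
$[\varrho,\Lambda\varrho]$, for $\theta$ and for all nearby parameters. So
$u_*$ is the only blow-up for these parameters. The blow-up is locally
constant in $\theta$, and therefore $u^0=u^1=\psi_l$.

\step{The general solution}
By Lemma~\ref{lem:vertex}, the rescalings of $u_{[0]}$ tend to $\psi_l$ at
both $0$ and $\infty$. Hence the monotone quantity in
Proposition~\ref{prop:known}(v) is constant, and $u_{[0]}=\psi_l$. This
completes the induction.
\end{proof}

\section{Limits of K\"ahler potentials}
We prove one compactness statement that applies both at infinity and along
a stratum. The intersection $Z=D_1\cap\dots\cap D_N$ is connected, has
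dimension $k$ and has trivial canonical bundle. A change of the metric on
$L$ changes $x$ by a bounded amount. By \cite{Yau} and the standard
extension of positive metrics from a submanifold, we may assume that the
curvature form $\omega_L=dd^cx_i$ is Ricci flat on $Z$.

Let $\phi$ be admissible and let $N=l+m$, where now $m\ge0$. Consider
sequences $T,\Lambda,R\to\infty$, with $T,\Lambda=o(R)$ if $m>0$, and a
sequence $\ell\in\cA$. We omit the index of the sequences. Put
\[
 \begin{gathered}
 \hat x=\Bigl(\frac{x_1}T,\dots,\frac{x_l}T,\ \Bigl(\frac{x_i-x_1-R\xi_i}\Lambda\Bigr)_{i>l}\Bigr),\\
 \hat\phi=(T^{2l+k}\Lambda^{2m})^{-1/n}\bigl(\phi-\ell(x)\bigr),\qquad
 \hat\omega=dd^c\hat\phi .
 \end{gathered}
\]
The map $\hat x$ takes values in the closure of $\Omega=\cC_l\times\R^m$.
Write $\hat r,\hat z,\hat t$ for the compositions of $r,z,t$ with it. The
functions $\hat z$ are pluriharmonic. For smooth $\Psi$,
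\begin{equation}\label{eq:ddc}
 dd^c\Psi(\hat x)=\Psi_{ab}\,i\partial\hat x_a\wedge\bar\partial\hat x_b+T^{-1}\Psi_r\,\omega_L .
\end{equation}
In particular $\Psi(\hat x)$ is plurisubharmonic if $\Psi$ is convex and
$\Psi_r\ge0$.

Cover $Z$ by finitely many charts $(\zeta,\sigma)$ in which $s_i=\zeta_i$.
Let $\hat w$ depend on $(-2d_i^{-1}\log\zeta_i)$ as $\hat x$ depends on
$x$. We call $(\hat w,\sigma)$ a \emph{logarithmic chart}. Over a compact
subset of $\Omega$ we have $\operatorname{Re}\hat w=\hat x+o(1)$. Functions
on $M$ are periodic in $\operatorname{Im}\hat w$ with periods tending to
zero, and the transition maps converge to those of $\C^N\times Z$. In the
coframe $(\partial\hat x_a,T^{-1/2}d\sigma)$ the forms $d\zeta_i$ are
exponentially small. Hence, over compact subsets of $\Omega$,
\begin{equation}\label{eq:ansatz}
 \bigl(dd^c\Psi(\hat x)\bigr)^n=\bigl(\Psi_r^k\det D^2\Psi+o(1)\bigr)\hat\omega^n .
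\end{equation}
This is the generalized Calabi ansatz of \cite{CL}. The constant factor in
$\mu$ is chosen to make it hold.

We divide all integrals of top degree forms by one constant for each term
of the sequence, so that $\hat x_*\hat\omega^n$ converges to Lebesgue
measure on $\Omega$. No mass collects on $\partial\Omega$, because the
preimages under $x$ of unit cubes have bounded $\mu$-measure.

Put $\Gamma(x',y)=|x'|^{\alpha_l}+|y|^2$ and
$\Sigma_a=\{\Gamma(\hat x)\le a\}$.

\begin{proposition}\label{prop:limit}
Suppose that for each $a$, along the tail of the sequence,
\begin{enumerate}[label=(H\arabic*)]
\item $C^{-1}\Gamma(\hat x)-C\le\hat\phi\le C\Gamma(\hat x)+C$ on
$\Sigma_a$, with $C$ independent of $a$;
\item the $\hat\omega$-neighborhood of $\Sigma_a$ of radius $a$ lies in a
fixed $\Sigma_{a'}$.
\end{enumerate}
Then, along a subsequence, the following hold for each $a$.
\begin{enumerate}[label=(\alph*)]
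\item Functions that are bounded and have bounded energy on each
$\Sigma_b$ subconverge in $L^1(\Sigma_a)$ to a function of $\hat x$.
\item The diameter of $\Sigma_a$ is bounded.
\item $\hat\phi-u(\hat x)\to0$ uniformly on $\Sigma_a$, where $u$ is a
solution on $\Omega$.
\item The eigenvalues of $\omega_u=dd^cu(\hat x)$ with respect to
$\hat\omega$ tend to one in $L^1$ over compact subsets of $\Omega$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:gradient} and (H2), $|\nabla\hat\phi|$ and $|\nabla\hat z|$
are bounded on each $\Sigma_a$.

\step{The convex limit}
In the logarithmic charts $\hat\phi$ subconverges in $L^1_{\loc}$ to a
plurisubharmonic function independent of $\operatorname{Im}\hat w$. The
limits patch together and are constant on the compact connected factor
$Z$. They define a convex function $u$ on $\Omega$. By the Hartogs lemma,
$\hat\phi\le u(\hat x)+o(1)$ over compact subsets of $\Omega$.

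The fibers of the holomorphic map $(s_i^{d_1}/s_1^{d_i})_{i>1}$ on $M$ have
positive dimension at every point, and $\hat z$ is constant on them. The
part of a fiber with $\hat t\le t_0$ is compact. Since $M$ is affine, each
point of this part can be joined within it to $\{\hat t=t_0\}$. By the
maximum principle,
\[
 \hat\phi\le u(\gamma(\hat z)+t_0,\hat z)+o(1)\quad\hbox{on }
 \Sigma_a\cap\{\hat t\le t_0\}.
\]
It follows that $u$ is nondecreasing in $r$. Hence
$U(x)=\inf\{u(x+t\ee):t\ge0,\ x+t\ee\in\Omega\}$ is a finite convex
extension of $u$ to $\R^N$. It also follows that
$\hat\phi\le U(\hat x)+o(1)$ on $\Sigma_a$.

\step{Proof of (a)}
Let $\Xi$ be a coordinate vector field of type $(1,0)$ in a logarithmic
chart. Then $|\Xi w|\le C|\nabla w|(\Xi\bar\Xi\hat\phi)^{1/2}$. The local
integrals of $\Xi\bar\Xi\hat\phi$ are bounded, and they tend to zero when
$\Xi=\partial_\sigma$. So the functions are bounded in $W^{1,1}_{\loc}$,
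and their limits are independent of $\sigma$ and
$\operatorname{Im}\hat w$. The part near $\partial\Omega$ has small
measure.

\step{Proof of (b)}
In a fixed coordinate cube, the mean $\hat\omega$-length of a segment is at
most $C\sum_\Xi\int(\Xi\bar\Xi\hat\phi)^{1/2}\le C$. So there are points
$p_0$ and a constant $L_0$ such that $B(p_0,L_0)$ contains half the cube.
For fixed $L>L_0$ let $w$ be a limit of
$\min\{\operatorname{dist}(p_0,\cdot),L\}$, given by (a). The Lipschitz
bound passes to the limit as $Dw\otimes Dw\le CD^2u$. After mollifying both
functions we obtain
\[
 |w(x)-w(\bar x)|^2\le C\bigl(Du(x)-Du(\bar x)\bigr)\cdot(x-\bar x).
\]
Take $\bar x=x+\ee$ and use $u_r\ge0$. For $\Gamma(x)\le b$, the points
$x+\ee$ lie in a compact convex subset of $\Omega$. Hence $w\le C(b)$ on
$\{\Gamma\le b\}$, with $C(b)$ independent of $L$.

By the first step and the connectedness of $Z$, each point of $\Sigma_a$
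can be joined to $p_0$ in a fixed $\Sigma_{a_1}$. Choose $b$ so that
$\Sigma_b$ contains the unit neighborhood of $\Sigma_{a_1}$, and take
$L>C(b)+3$. If $\Sigma_a\not\subset B(p_0,L)$, there is
$p\in\Sigma_{a_1}$ at distance $L$ from $p_0$. The ball
$B(p,1)\subset\Sigma_b$ has measure bounded below by Bishop--Gromov
comparison. This contradicts $w\le C(b)$.

\step{Uniform convergence}
Let $p\in\Sigma_a$ and $\eps>0$. By (b), $B(p,\eps)$ has measure at least
$c(\eps)>0$. Apply \eqref{eq:mean} to the bounded subharmonic function
$(\hat r-\hat r(p)+\eps)^+$. We find that $\hat r>\hat r(p)-\eps$ on a
subset of this ball with measure bounded below. By the $L^1$ convergence,
this subset contains a point $p'$ with $\hat\phi(p')\ge U(\hat x(p'))-\eps$.
The gradient bounds and the monotonicity of $U$ give
$\hat\phi(p)\ge U(\hat x(p))-C\eps$.

\step{The equation and the boundary condition}
For a Borel set $E$ put $\mathcal M_U(E)=\int_{\partial U(E)}s^kdp$. This
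measure depends weakly continuously on $U$. The Chern--Levine--Nirenberg
inequalities hold uniformly over compact subsets of $\Omega$. Indeed, by
\eqref{eq:ddc} a cutoff satisfies
$\pm dd^c\chi(\hat x)\le C\,dd^c(|\hat x|^2+C\hat r)$, and the last form has
locally bounded volume by \eqref{eq:ansatz}. Thus, for
$\chi\in C_c^\infty(\Omega)$ and a mollification $\Psi$ of $U$,
\[
 \Bigl|\int\chi(\hat x)\bigl(\hat\omega^n-(dd^c\Psi(\hat x))^n\bigr)\Bigr|
 \le C\sup_{\operatorname{supp}\chi(\hat x)}|\hat\phi-\Psi(\hat x)| .
\]
By \eqref{eq:ansatz}, $\mathcal M_U=dx$ on $\Omega$.

Let $U_\eta$ be a mollification of $U(\cdot-2\eta\ee)$ at a scale much
smaller than $\eta$. Then $\mathcal M_{U_\eta}$ is supported in
$\{t\ge\eta\}$. For $h,\eps>0$ put $\Psi=(1-\eps)U_\eta+\eps h$. Within a
large $\Sigma_a$, the set $\{\hat\phi<\Psi(\hat x)\}$ lies between
$\{U(\hat x)<h-\eps\}$ and $\{U(\hat x)<h+\eps\}$, for small $\eta$ and
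along the tail of the sequence. Apply the comparison principle \cite{BT} on
this set, pass to the limit, and let $\eta\to0$. We obtain
\[
 (1-\eps)^n\mathcal M_U(\{U<h-\eps\})\le|\Omega\cap\{u\le h+\eps\}| .
\]
Let $\eps\to0$. It follows that $\mathcal M_U$ has no mass outside
$\Omega$.

Since $u$ is superlinear by (H1), $V$ is finite and $Du$ transports $dx$ on
$\Omega$ to $s^kdp$ on $\cH$. The functions $U-p\cdot x$ and $V-x\cdot p$
are coercive for $p\in\cH$ and $x\in\Omega$, respectively. By
\cite[Lemmas~2.3 and~2.4]{LLMZ}, $U$ and $V$ are $C^1$ and are strictly
convex on $\cl\Omega$ and $\cl\cH$. So $DU:\cl\Omega\to\cl\cH$ is a
homeomorphism. Thus $W>0$ in $\Omega$ and $W=0$ on $\partial\Omega$.
Interior regularity for strictly convex solutions completes the proof of
(c).

\step{Proof of (d)}
Denote the eigenvalues by $\lambda_i$. For $0\le\chi\in C_c^\infty(\Omega)$,
\[
 \int\chi(\hat x)\sum_i(\lambda_i-1)\,\hat\omega^n
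 =n\int\bigl(u(\hat x)-\hat\phi\bigr)\,dd^c\chi(\hat x)\wedge\hat\omega^{n-1}\to0 .
\]
By \eqref{eq:ansatz}, $\sum_i\log\lambda_i\to0$ uniformly on the support.
So the nonnegative function $\sum_i(\lambda_i-1-\log\lambda_i)$ tends to
zero in $L^1$, and (d) follows.
\end{proof}

By (b), (H2) and \eqref{eq:mean}, for each $a$ there is $a'$ such that
\begin{equation}\label{eq:boxmean}
 \sup_{\Sigma_a}w\le C\int_{\Sigma_{a'}}w\,\hat\omega^n
 \qquad\hbox{if }w\ge0\hbox{ and }\Delta w\ge0\hbox{ on }\Sigma_{a'} .
\end{equation}

\section{Uniqueness and splitting along the strata}
We first prove uniqueness. We then apply it to the pair $(Y,D_Y)$.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Take $m=0$ and $\ell=0$, so that $\hat x=x/T$ and
$\hat\phi=T^{-\alpha_N}\phi$. Condition (H1) follows from
\eqref{eq:admissible}. Since $\phi$ is bounded below, \eqref{eq:harnack}
gives (H2). By Proposition~\ref{prop:limit}, each limit is a solution with
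$0\le u\le C|x|^{\alpha_N}$. By Theorem~\ref{thm:real} it equals $\psi_N$.
This proves the asymptotic formula.

Let $\phi_0,\phi_1$ be admissible. Regard $\cA$ as a space of pluriharmonic
functions on $M$, and put
\[
 e(T)=T^{-\alpha_N}[\phi_1-\phi_0]_{\{|x|\le T\}} .
\]
This function is bounded for large $T$. Suppose
$\phi_1-\phi_0\notin\cA$. Then there is a sequence $T\to\infty$ with
$e(T)\ge\frac12\sup_{T'\ge T}e(T')>0$. Subtract the best approximation on
$\Sigma_1=\{|x|\le T\}$ and divide by the error. By \eqref{eq:telescope},
the resulting functions $v$ satisfy
\[
 [v]_{\Sigma_1}=1,\qquad|v|\le C(1+|\hat x|)^{\alpha_N}.
\]
The two volume forms agree, so the arithmetic-geometric mean inequality
gives $\Delta_{\hat\omega_0}v\ge0\ge\Delta_{\hat\omega_1}v$. By the
Caccioppoli inequality and Proposition~\ref{prop:limit}(a), $v$
subconverges in each $L^1(\Sigma_a)$ to a function $f(\hat x)$.

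Let $\chi\ge0$ be a test function, and let $\cL$ be the linearized operator
at $\psi_N$. Near $\partial\cC_N$, the function $\chi(\hat x)$ depends
locally only on $\hat z$. Hence $\Delta_{\hat\omega_j}\chi(\hat x)$ is
bounded there, by \eqref{eq:gradient}. By \eqref{eq:ddc} and
Proposition~\ref{prop:limit}(d), it follows that
\[
 \Delta_{\hat\omega_j}\chi(\hat x)-(\cL\chi)(\hat x)\to0\quad\hbox{in }L^1,\qquad j=0,1 .
\]
The two differential inequalities for $v$ now give
$\int f\cL\chi\ge0$ and $\int f\cL\chi\le0$. Every test function is a
difference of nonnegative ones. So $f$ is smooth in the interior and is a
Neumann solution. By Proposition~\ref{prop:liouville}, $f\in\cA$. Apply
\eqref{eq:boxmean} to $(v-f(\hat x))^+$ with $\hat\omega_0$, and to
$(v-f(\hat x))^-$ with $\hat\omega_1$. We obtain $v-f(\hat x)\to0$
uniformly on $\Sigma_1$. This contradicts $[v]_{\Sigma_1}=1$.
\end{proof}

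\begin{proof}[Proof of Theorem~\ref{thm:strata}]
Near $(0,\xi)\in\partial\cC_N$ use the coordinates $x'=(x_1,\dots,x_l)$ and
$y_i=x_i-x_1-\xi_i$. By Lemma~\ref{lem:face} and Theorem~\ref{thm:real}, the
rescalings of $\psi_N$ at this point converge, along some sequence of
heights $\theta\to0$, to
\[
 \Phi(x',y)=c_1\psi_l(x')+Q(y).
\]
Fix this limit. Let $\ell_R\in\cA$ be the tangent plane of $\psi_N$ at
$(0,R\xi)$, and put
\[
 \begin{gathered}
 \phi_R=R^{\alpha_l-\alpha_N}\bigl(\phi-\ell_R(x)\bigr),\qquad\omega_R=dd^c\phi_R,\\
 y^R_i=R^{\frac{\alpha_l}2-1}(x_i-x_1-R\xi_i),\qquad
 \Phi_R=\Phi(x',y^R),\qquad E_h=\{\Phi_R\le h\}\subset M .
 \end{gathered}
\]
For $1\ll h\ll R^{\alpha_l}$, the function $h^{-1}\phi_R$ is the rescaling
of the preceding section with $T=h^{1/\alpha_l}$ and
$\Lambda=h^{1/2}R^{1-\alpha_l/2}$. We call it the rescaling at height $h$.

Take any sequence $R\to\infty$. We shall find a subsequence with a limit
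that depends only on $\Phi$, which proves the theorem. Let
$H=\theta R^{\alpha_l}$, where $\theta$ runs through the chosen heights so
slowly that $H\to\infty$ and
\begin{equation}\label{eq:top}
 \begin{gathered}
 \phi_R-\Phi_R=o(H)\quad\hbox{on }E_{aH},\\
 \phi_R\ge-o(H)\quad\hbox{on }\{\rho\le aR\},
 \end{gathered}
\end{equation}
for each $a$. This is possible by Theorem~\ref{thm:unique}. With $C_n\ge1$
from \eqref{eq:harnack} and $C_0=4C_n$, consider the property
\begin{equation}\label{eq:engulf}
 B_{\omega_R}(p,\sqrt h)\subset E_{C_0h}\quad\hbox{for all }p\in E_h .
\end{equation}
It holds for $H\le h\le aH$ when $R$ is large. Indeed, by
\eqref{eq:admissible} and \eqref{eq:harnack}, the ball of radius $2\sqrt h$
lies in $\{\rho\le CR\}$. Then \eqref{eq:top} and \eqref{eq:harnack} give
$\phi_R\le3C_nh$ on the ball of radius $\sqrt h$. So this ball cannot meet
$\partial E_{C_0h}$. Thus Proposition~\ref{prop:limit} applies at height
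$H$, with limit $\Phi$.

\step{Holomorphic vector fields and one-forms}
The variety $X^\circ=X\setminus(D_1\cup\dots\cup D_l)$ is affine. For
$i>l$, the restriction of $\zeta_i\partial_{\zeta_i}$ to $Y$ is a section of
$T_X(-\log D)$ that does not depend on the coordinates. Extend it from
$Y\cap X^\circ$ to a regular section on $X^\circ$. Let $\Xi_i$ be this
extension multiplied by $-\frac{d_i}2R^{1-\alpha_l/2}$. On $E_{aH}$ we have
$x_j=o(R)$ for $j\le l$ and $x_i\ge cR$ for $i>l$. The extension has poles
of finite order. Hence, on $E_{aH}$, the quantities
\[
 2\,\Xi_iy_j^R-\delta_{ij},\qquad\Xi_ix',\qquad\diver_\mu\Xi_i,\qquad|\Xi_i|_{\omega_L}
\]
are $O(e^{-cR})$. Let $G$ be the Gram matrix of the fields $\Xi_i$ with
respect to $\omega_R$. Let $G^*$ be the Gram matrix of the holomorphic
forms $2\partial y^R_i$. Set $G_0=\frac14D^2Q$. We claim that
\begin{equation}\label{eq:gram}
 G\to G_0,\qquad G^*\to G_0^{-1}\quad\hbox{uniformly on }E_H .
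\end{equation}

Work in the rescaling at height $H$. By \eqref{eq:gradient}, $G^*$ is
bounded on each $E_{aH}$. We have $G_{ii}=\Xi_i\bar\Xi_i\phi_R$. Multiply by
a cutoff $\chi(\hat x)$ and integrate by parts twice with respect to $\mu$.
By the estimates for $\Xi_i$, the matrix $G$ is bounded in each
$L^1(E_{aH})$. It is then uniformly bounded by \eqref{eq:boxmean}. By
Proposition~\ref{prop:limit}(d), the two limits in \eqref{eq:gram} hold in
measure. For each constant vector $b$, the functions
$(G(b,\bar b)-G_0(b,\bar b))^+$ and $(G^*(b,\bar b)-G_0^{-1}(b,\bar b))^+$
are subharmonic. So \eqref{eq:boxmean} gives
\[
 G\le G_0+o(1),\qquad G^*\le G_0^{-1}+o(1)\quad\hbox{on }E_H .
\]
The fields and the forms are dual up to $o(1)$. By the Cauchy--Schwarz
inequality, each upper bound implies the lower bound for the other matrix.
This proves \eqref{eq:gram}.

\step{Descent to bounded heights}
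Fix a large $h_*$ and a small $\eps\le\frac1{4C_0}$. Put
$e(h)=h^{-1}[\phi_R-\Phi_R]_{E_h}$. Let $h_R$ be the least number of the
form $2^jh_*$, $j\ge0$, such that $e\le\eps$ on $[h_R,4C_0H]$. By
\eqref{eq:top}, $h_R/H\to0$.

Property \eqref{eq:engulf} holds for all $h\in[h_R,H]$. To see this,
suppose it holds for $4h$, and let $p\in E_h$. Then
$B(p,2\sqrt h)\subset E_{4C_0h}$. On this set $|\phi_R-\ell-\Phi_R|\le h$
for some $\ell\in\cA$. The function $\phi_R-\ell+h$ is at least
$\Phi_R\ge0$ on the ball and at most $3h$ at $p$. By \eqref{eq:harnack},
$\Phi_R\le C_0h$ on $B(p,\sqrt h)$.

Subtract from $\phi_R$ the best approximation to $\phi_R-\Phi_R$ on
$E_{h_R}$. Elements of $\cA$ grow at most like $h^{1/\alpha_l}$ on $E_h$.
So, if $\eps$ is small, \eqref{eq:telescope} gives
\begin{equation}\label{eq:twosided}
 |\phi_R-\Phi_R|\le\frac12(\Phi_R+h_R)\quad\hbox{on }E_H .
\end{equation}

Suppose $h_R\to\infty$ along a subsequence. By \eqref{eq:engulf} and
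\eqref{eq:twosided}, Proposition~\ref{prop:limit} applies at height $h_R$.
Let $u$ be the limit. Passing to the limit in
$G_{ij}=\Xi_i\bar\Xi_j\phi_R$ in the sense of distributions, we obtain
$D^2_yu=D^2Q$ from \eqref{eq:gram}. By
Proposition~\ref{prop:known}(iv), $u_{[0]}=c_1\psi(x')+Q(y+Bx')$ for a
solution $\psi$ on $\cC_l$. The growth bound in \eqref{eq:twosided} forces
$B=0$, and $\psi=\psi_l$ by Theorem~\ref{thm:real}. Hence $e\to0$ uniformly
on $[\frac12h_R,h_R]$, contrary to the choice of $h_R$. We conclude that
$h_R$ is bounded.

\step{The smooth limit}
By \eqref{eq:twosided}, $\phi_R$ is bounded on each fixed $E_h$. The set
$E_h$ lies in a compact subset of $X^\circ$ independent of $R$. Embed
$X^\circ$ in affine space. By \eqref{eq:engulf} and \eqref{eq:gradient},
the coordinate functions have bounded $\omega_R$-gradient on $E_h$. By
\eqref{eq:gram} the same holds for $y^R$. Also
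$y^R\circ F_R\to\operatorname{Re}w$ smoothly. Therefore $F_R^*\omega_R$ is
bounded below by a fixed K\"ahler form on each compact set.

The volume forms $F_R^*\omega_R^n$ converge smoothly. Their limit is a
fixed multiple of the product of the residue volume form on
$Y\setminus D_Y$ and Lebesgue measure on $\C^m$. So the metrics are also
bounded above. By the Evans--Krylov and Schauder estimates,
$\phi_R\circ F_R$ subconverges smoothly. A change of the coordinates
$(\sigma,\zeta)$ changes $w$ by $o(1)$. Hence the limits patch to a function
$\phi_\infty$ on $(Y\setminus D_Y)\times\C^m$.

By \eqref{eq:gram}, the $w$ block of $dd^c\phi_\infty$ is $G_0$, and the $w$
block of its inverse is $G_0^{-1}$. So the mixed block vanishes. Since the
form is closed,
\[
 dd^c\phi_\infty=dd^c\varphi+\omega_0,\qquad
 \varphi=\phi_\infty(\cdot,0),\qquad\omega_0=dd^cQ(\operatorname{Re}w).
\]
By \eqref{eq:twosided}, $\varphi$ has the growth in \eqref{eq:admissible}
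with exponent $\alpha_l$. By \eqref{eq:engulf}, a path of finite length in
$(Y\setminus D_Y)\times\{0\}$ stays in a set where $x'$ is bounded. Thus
$dd^c\varphi$ is complete. Its volume form is a multiple of the residue
volume form, with a factor determined by $Q$. So $\varphi/c$ is admissible
for $(Y,D_Y)$, for a constant $c>0$ determined by $Q$. By
Theorem~\ref{thm:unique}, $dd^c\varphi=c\,\omega_{Y,D_Y}$.
\end{proof}

\end{document}
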